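\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amssymb,tikz}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Rossby's law for horizontal convection]{Rossby's one-fifth law for horizontal convection at large Prandtl number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a Boussinesq fluid in a rigid container, in dimension two or three, driven only by a non-uniform temperature on the bottom. Rossby argued in 1965 that the Nusselt number of this flow grows like $\Ra^{1/5}$, while the best rigorous estimate has been an upper bound of order $\Ra^{1/3}$. We prove that \emph{every} Leray--Hopf solution satisfies $c\,\Ra^{1/5}\leq \Nus\leq C\,\Ra^{1/5}$ when $\Ra$ is large and $\Ra^{2/5}\leq\Pra\leq\infty$. The velocity and the overturning near the bottom follow Rossby's scaling as well, and all constants are independent of the depth. In the first part, we bound the heat flux by the quadratic form of a compact self-adjoint operator on a thin layer. In the second part, we estimate this form along the nonlinear evolution. The same approach proves the two-thirds law for the dependence of heat transport on diffusivity in a frictional-geostrophic ocean.
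\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is horizontal convection, the motion of a fluid that is heated and cooled along one and the same horizontal boundary. It is the basic model of a circulation driven by the contrast in surface temperature between the equator and the poles. As in the laboratory, we put the forcing at the bottom. The oceanic configuration is obtained by turning the picture upside down and exchanging hot and cold.
\begin{center}
\begin{tikzpicture}
\fill[gray!25] (0,0) rectangle (8,0.5);
\draw[line width=1pt] (0,0) rectangle (8,2.8);
\draw[dashed] (0,0.5)--(8,0.5);
\draw[->,thick] (2,0.25)--(6,0.25);
\draw[->,thick] (7.5,0.7)--(7.5,2.2);
\draw[->,thick] (6,2.4)--(2,2.4);
\draw (4,1.5) node {\textit{fluid}};
\draw (1.2,-0.35) node {\textit{cold}};
\draw (6.8,-0.35) node {\textit{hot}};
\draw (8.7,0.5) node {$z=\delta$};
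\draw (8.75,2.8) node {$z=H$};
\end{tikzpicture}
\end{center}

Let $d\in\{2,3\}$ and let $\Sigma\subset\R^{d-1}$ be a bounded connected Lipschitz domain. The fluid fills $\Omega=\Sigma\times(0,H)$. We write $x=(y,z)$ for a point and $u=(u_h,u_d)$ for the velocity. The temperature $T$ is prescribed on $\Gamma_0=\Sigma_0\times\{0\}$, where $\Sigma_0\subset\Sigma$ is open, and the rest of the boundary is insulated. In diffusive units based on the horizontal size of the container, the Boussinesq equations read
\begin{equation}\label{EqB}
\begin{cases}
\Pra^{-1}(\partial_tu+u\cdot\nabla u)+\nabla p=\Delta u+\Ra\,Te_d &\text{in }\Omega,\\
\dv u=0 &\text{in }\Omega,\\
\partial_tT+u\cdot\nabla T=\Delta T &\text{in }\Omega,\\
u=0 &\text{on }\partial\Omega,\\
T=g &\text{on }\Gamma_0,\\
\partial_nT=0 &\text{on }\partial\Omega\setminus\Gamma_0.
\end{cases}
\end{equation}
Here $\Ra>0$ is the Rayleigh number and $\Pra\in(0,\infty]$ is the Prandtl number. We assume that
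\begin{equation}\label{AssumeG}
g\in C_c^2(\R^{d-1}),\qquad 0\leq g\leq1,\qquad g\text{ is not constant on }\Sigma_0.
\end{equation}
This covers a smooth profile along the whole bottom, and also a hot plate and a cold plate separated by an insulating gap. Following \cite{PY02,SKB04,RCLY20}, we measure the heat transport by
\begin{equation}\label{DefNu}
\Nus(t)=\frac1t\int_0^t\!\int_\Omega|\nabla T|^2\,dx\,ds .
\end{equation}
The customary Nusselt number is the long-time value of \eqref{DefNu} divided by its value for pure conduction, a factor independent of $\Ra$ and $\Pra$. For two plates held at temperatures $1$ and $0$, the long-time value of \eqref{DefNu} is the mean heat flux through the hot plate.

Rossby \cite{Ros65} predicted the size of $\Nus$ as follows. In a bottom layer of thickness $\delta$ with horizontal velocity $U$, advection balances diffusion if $U\sim\delta^{-2}$, and the viscous torque balances the buoyancy torque if $U\delta^{-3}\sim\Ra$. Hence
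\begin{equation}\label{Rossby}
\delta\sim\Ra^{-1/5},\qquad U\sim\Ra^{2/5},\qquad \Nus\sim\Ra^{1/5}.
\end{equation}
This reasoning supposes a steady laminar layer with no small horizontal scales. The supposition is doubtful even for $\Pra=\infty$. The fluid above the hot part of the bottom is unstably stratified, and the Rayleigh number $\Ra\,\delta^3$ of the layer tends to infinity. Our goal is to prove \eqref{Rossby}, from above and from below, for all solutions at large Prandtl number, with no hypothesis on their structure. The statements are given in Section \ref{SectMain}.

An operator similar to ours appears in the treatment of the viscous Rayleigh--Taylor problem by Nguyen \cite{Ngu22}, which builds on \cite{LN22}. There the problem in an infinitely deep fluid is reduced to the layer that carries the density gradient. With the unknown growth rate frozen, the viscous operator on this layer is defined by a coercive bilinear form and inverted. This gives a compact self-adjoint operator that converts buoyancy into vertical velocity, and the growth rate is recovered at the end from a scalar equation. Our proof proceeds as follows, with the thickness of the layer as the frozen parameter:
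\begin{enumerate}
\item[Step 1.] write the heat flux through a layer of thickness $\delta$ as the work of buoyancy on a solenoidal field supported in the layer, up to a small remainder;
\item[Step 2.] bound this work by the quadratic form of the buoyancy-to-velocity operator on the cells of size $\delta$ that cover the layer;
\item[Step 3.] bound the quadratic form by the viscous dissipation, using the nonlinear equations in each cell;
\item[Step 4.] choose $\delta$, which at large $\Pra$ leads to the equation $\Ra\,\delta^5=1$.
\end{enumerate}
The lower bound comes from evaluating the work of buoyancy on one explicit field in the same layer.

Let us turn to earlier work; a survey can be found in \cite{HG08}. Paparella and Young \cite{PY02} showed that the mean viscous dissipation is at most $C\,\Ra$. Using this constraint, Siggers, Kerswell and Balmforth \cite{SKB04} proved $\Nus\leq C\,\Ra^{1/3}$ for all $\Pra$. The same exponent was obtained in \cite{WY09}, and the constant was improved in \cite{RBLY20}. To our knowledge the exponent has not been lowered since, even for $\Pra=\infty$, and no lower bound growing with $\Ra$ has been published for \eqref{EqB}. For $\Pra=\infty$, Chiu-Webster, Hinch and Lister \cite{CHL08} found the scaling \eqref{Rossby} in steady planar flows by computation and formal asymptotics, and time-dependent flows were computed in \cite{RH19}. Other exponents, among them $1/4$ and $1/6$, have been proposed for large Prandtl numbers \cite{SGL16,SW16}. The recent theory of the ultimate regime in \cite{SL26} still takes the bound of \cite{SKB04} as its rigorous constraint.

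For Rayleigh--B\'enard convection between rigid plates, the upper bounds at large Prandtl number agree with the expected exponent \cite{DOR06,CNO16}. In that problem no nontrivial lower bound can hold for all solutions, since the conductive state persists; see \cite{FP26} for a discussion and for a lower bound under random forcing.

Several of our tools are borrowed. The dissipation bound is that of \cite{PY02}. The background temperature goes back to \cite{Hop41,DC96} and is used as in \cite{SKB04}. Cutting off a solenoidal field through its stream function is a device of Hopf \cite{Hop41} and Kato \cite{Kat84}. Testing the momentum equation against a fixed field, as we do for the lower bound, follows Doering and Foias \cite{DF02}. Weighted forms of the Stokes relation between temperature and vertical velocity were exploited in \cite{DOR06}, and the separate treatment of space-time cells with small and large dissipation is familiar from \cite{CKN82,VY23}.

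The paper is arranged in the following way. Section \ref{SectMain} defines weak solutions and states three theorems. Section \ref{SectLinear} carries out Steps 1 and 2, and Section \ref{SectApriori} carries out Step 3. The theorems are proved in Section \ref{SectNonlinear}. Standard inequalities are collected in Appendix \ref{AppUseful}.

The letters $c,C,K$ denote positive constants that depend only on $\Sigma$, $\Sigma_0$ and $g$. In particular they do not depend on $\Ra$, $\Pra$, $H$ or the solution. We write $a\asymp b$ if $cb\leq a\leq Cb$. The norm of $L^2(D)$ is $\|\cdot\|_D$, and $\|\cdot\|=\|\cdot\|_\Omega$. Velocity fields are extended by zero outside $\Omega$.

\section{The governing equations and main results}\label{SectMain}

\subsection{Weak formulation}

For a bounded open set $D\subset\R^d$ let
\[
\cV(D)=\{\zeta\in H_0^1(D)^d:\ \dv\zeta=0\}.
\]
Let $\cH$ be the closure in $L^2(\Omega)^d$ of the solenoidal fields of $C_c^\infty(\Omega)^d$, and let $X$ be the space of functions in $H^1(\Omega)$ whose trace vanishes on $\Gamma_0$.

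A \emph{weak solution} of \eqref{EqB} is a pair $(u,T)$ with
\[
u\in L^2_{loc}([0,\infty);\cV(\Omega)),\qquad T\in L^\infty((0,\infty)\times\Omega),\qquad T-g\in L^2_{loc}([0,\infty);X),
\]
such that for all $\zeta\in\cV(\Omega)$ and $\varphi\in X$, in the sense of distributions in time,
\begin{align}
\frac1\Pra\Big(\frac d{dt}\int_\Omega u\cdot\zeta-\int_\Omega u\otimes u:\nabla\zeta\Big)+\int_\Omega\nabla u:\nabla\zeta&=\Ra\int_\Omega T\zeta_d,\label{WeakU}\\
\frac d{dt}\int_\Omega T\varphi&=\int_\Omega(Tu-\nabla T)\cdot\nabla\varphi.\label{WeakT}
\end{align}
If $\Pra<\infty$, we also require that $u$ be weakly continuous from $[0,\infty)$ to $L^2$ and that
\begin{equation}\label{EnergyIne}
\frac{\|u(t)\|^2-\|u(0)\|^2}{2\,\Pra}+\int_0^t\|\nabla u\|^2\leq\Ra\int_0^t\!\int_\Omega Tu_d\qquad\text{for all }t>0.
\end{equation}
If $\Pra=\infty$, the terms containing $1/\Pra$ are dropped and \eqref{EnergyIne} follows from \eqref{WeakU}. These are the usual Leray--Hopf solutions, which exist for all data $u(0)\in\cH$ and $T(0)\in L^\infty(\Omega)$. Since $T$ is bounded, \eqref{WeakT} gives $\partial_tT\in L^2_{loc}([0,\infty);X')$. Thus $T$ is continuous with values in $L^2(\Omega)$, and \eqref{WeakT} may be tested with functions in $L^2_{loc}([0,\infty);X)$.

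For a quantity $F$ depending on time we put
\[
\overline F=\overline F(t)=\frac1t\int_0^tF(s)\,ds,
\]
and for scalar $F\geq0$ we put $\langle F\rangle=\limsup_{t\to\infty}\overline F(t)$. The symbol $o(1)$ refers to $t\to\infty$, with the solution and all parameters fixed. The overturning stream function of a field $v$, and the root mean square of a function over the layer $\Omega_\delta=\Sigma\times(0,\delta)$, are
\[
\Psi[v](y,z)=\int_0^zv_h(y,z')\,dz',\qquad |F|_\delta=\delta^{-1/2}\|F\|_{\Omega_\delta}.
\]

\subsection{Main results}

Let $\delta_R=\Ra^{-1/5}$. The first theorem is an upper bound for all Prandtl numbers.

\begin{theorem}\label{ThmUpper}
Assume \eqref{AssumeG}, $0<\Pra\leq\infty$ and $\delta_R\leq\min(1,H)$. Every weak solution of \eqref{EqB} satisfies
\begin{equation}\label{UpperBound}
\limsup_{t\to\infty}\Nus(t)\leq C\Big(\Ra^{1/5}+\Big(\frac{\Ra}{1+\Pra}\Big)^{1/3}\Big).
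\end{equation}
\end{theorem}

The second theorem is Rossby's law.

\begin{theorem}\label{ThmRossby}
Assume \eqref{AssumeG}. There is $K\geq1$ such that, if $K\delta_R\leq\min(1,H)$, every weak solution of \eqref{EqB} has the following properties for all sufficiently large $t$.
\begin{enumerate}
\item If $\Ra^{1/5}\leq\Pra\leq\infty$, then $\Nus(t)\geq c\,\Ra^{1/5}$.
\item If $\Ra^{2/5}\leq\Pra\leq\infty$, then
\begin{equation}\label{Law1}
\Nus(t)\asymp\Ra^{1/5},\qquad |\Psi[\overline u]|_{\delta_R}\asymp\Ra^{1/5},\qquad |\overline u_h|_{\delta_R}\asymp\Ra^{2/5},
\end{equation}
and
\begin{equation}\label{Law2}
\overline{\|\nabla u\|^2}\asymp\Ra,\qquad \int_\Sigma\big(\overline T(y,H)-\overline T(y,0)\big)\,dy\asymp1.
\end{equation}
\end{enumerate}
\end{theorem}

Only the waiting time depends on the solution. By \eqref{Law1}, no exponent other than $1/5$ can persist as $\Ra\to\infty$ in the range $\Pra\geq\Ra^{2/5}$. By \eqref{Law2}, the dissipation bound of \cite{PY02} is attained up to a constant, and the top is on average warmer than the bottom by a fixed amount. In terms of the viscosity $\nu$ and the diffusivity $\kappa$ one has $\Ra\propto(\nu\kappa)^{-1}$ and $\Pra=\nu/\kappa$. So the range in (2) includes the limit $\kappa\to0$ at fixed viscosity, and it allows $\nu$ to vanish as fast as $\kappa^{3/7}$.

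We do not settle the limit $\Ra\to\infty$ at fixed finite $\Pra$. There \eqref{UpperBound} has the exponent of \cite{SKB04}, and Rossby's law is predicted to fail eventually \cite{SL26}. Our proof also uses the no-slip condition on the bottom.

The third theorem concerns the frictional-geostrophic model of the large-scale ocean, in which inertia is neglected and viscosity is replaced by a linear drag (see \cite{Sal86}):
\begin{equation}\label{EqFG}
\mathsf Au+\nabla p=Te_d,\qquad\dv u=0,\qquad\partial_tT+u\cdot\nabla T=\kappa\Delta T,
\end{equation}
where
\[
\mathsf Au=\big(u_h+f(y)u_h^\perp,\ \varepsilon u_d\big).
\]
Here $f\in L^\infty(\Sigma)$ is the Coriolis parameter, with $f=0$ if $d=2$, and $0<\varepsilon\leq1$. The limit $\varepsilon\to0$ is hydrostatic. We impose $u\cdot n=0$ and the thermal boundary conditions of \eqref{EqB}. In a weak solution, $T$ belongs to the same class as before and satisfies \eqref{WeakT} with $\kappa\nabla T$ in place of $\nabla T$, while $u(t)\in\cH$ is determined by
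\begin{equation}\label{WeakFG}
\int_\Omega\mathsf Au\cdot\zeta=\int_\Omega T\zeta_d\qquad\text{for all }\zeta\in\cH.
\end{equation}
Classical scaling theory of the thermocline predicts that heat transport and overturning are proportional to $\kappa^{2/3}$; see \cite{RS59} and the discussion in \cite{Bry87}.

\begin{theorem}\label{ThmFG}
Assume \eqref{AssumeG}. There is $K\geq1$ such that, if $K\kappa^{1/3}\leq\min(1,H)$, every weak solution of \eqref{EqFG} satisfies, for all sufficiently large $t$,
\[
\kappa\,\Nus(t)\asymp\kappa^{2/3},\qquad|\Psi[\overline u]|_{\kappa^{1/3}}\asymp\kappa^{2/3}.
\]
The constants may now depend on $\|f\|_{L^\infty}$, but not on $\kappa$, $\varepsilon$ or $H$.
\end{theorem}

For $f=0$ and $\varepsilon=1$, system \eqref{EqFG} describes a porous medium with Rayleigh number $1/\kappa$, and the theorem gives $\Nus\asymp\Ra^{1/3}$.

\section{The linear analysis}\label{SectLinear}

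Throughout this section and the next, $\delta\in(0,\min(1,H)]$ is fixed. Time plays no role in this section.

\subsection{Reduction to the layer $\Omega_\delta$}

For $j\in\mathbb Z^{d-1}$ let
\[
q_j=\delta\big(j+(-1,1)^{d-1}\big),\qquad Q_j=q_j\times(0,\delta),\qquad D_j=Q_j\cap\Omega.
\]
Sums over $j$ run over the indices for which $D_j$ is not empty. Every point belongs to at most $2^{d-1}$ of the boxes $Q_j$. Fix a partition of unity $\theta_j\in C_c^\infty(q_j)$ on $\R^{d-1}$ with $|\nabla^k\theta_j|\leq C\delta^{-k}$ for $k\leq2$.

Let $\chi$ be a fixed smooth function on $[0,\infty)$ with $\chi(0)=1$ and $\chi=0$ on $[1/2,\infty)$. Set
\begin{equation}\label{DefTheta}
\Theta(y,z)=g(y)\chi(z/\delta),\qquad\phi(y,z)=g(y)\chi'(z/\delta).
\end{equation}
Then $\Theta=g$ on $\Gamma_0$ and $\|\nabla\Theta\|^2\leq C/\delta$. The functions $\phi$ and $\theta_j\phi$ have derivatives of order $k\leq2$ bounded by $C\delta^{-k}$.

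Multiplication by a function $\omega$ does not preserve solenoidal fields. We replace it with
\begin{equation}\label{DefM}
\cM_\omega v=\omega v+\big(\partial_z\omega\,\Psi[v],\ -\nabla_h\omega\cdot\Psi[v]\big),
\end{equation}
which is linear in both $\omega$ and $v$.

\begin{lemma}\label{LemCutoff}
The following statements hold.
\begin{enumerate}
\item If $v\in\cH$, then $\cM_\phi v\in\cH$, and
\[
\|(\cM_\phi v)_h\|\leq C\|v_h\|,\qquad\|(\cM_\phi v)_d\|\leq C\|v\|.
\]
\item If $v\in\cV(\Omega)$, then $\cM_{\theta_j\phi}v\in\cV(D_j)$ and $\|\nabla\cM_{\theta_j\phi}v\|\leq C\|\nabla v\|_{D_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Psi=\Psi[v]$. The bounds in (1) follow from \eqref{DefM} and \eqref{EstPsi}. For $\omega=\theta_j\phi$ and any $v\in H^1_0(\Omega)^d$, the product rule, \eqref{EstPoincare} and \eqref{EstPsi} give
\[
\|\nabla\cM_\omega v\|\leq C\big(\|\nabla v\|_{Q_j}+\delta^{-1}\|v\|_{Q_j}+\delta^{-1}\|\nabla\Psi\|_{Q_j}+\delta^{-2}\|\Psi\|_{Q_j}\big)\leq C\|\nabla v\|_{D_j}.
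\]

If $v\in C_c^\infty(\Omega)^d$, then $\Psi$ vanishes near the bottom and near the side wall, while $\phi$ vanishes for $z\geq\delta/2$. Hence $\cM_\phi v\in C_c^1(\Omega)^d$ and $\cM_{\theta_j\phi}v\in C_c^1(D_j)^d$. By density, $\cM_{\theta_j\phi}$ maps $H_0^1(\Omega)^d$ into $H_0^1(D_j)^d$.

If $v\in\cV(\Omega)$, then
\begin{equation}\label{EqStream}
v=(\partial_z\Psi,-\dv_h\Psi),\qquad\text{and therefore}\qquad\cM_\omega v=\big(\partial_z(\omega\Psi),-\dv_h(\omega\Psi)\big).
\end{equation}
So $\cM_\omega v$ is solenoidal, which proves (2). Finally, if $v$ is a solenoidal field in $C_c^\infty(\Omega)^d$, then $\cM_\phi v$ is a solenoidal field in $C_c^1(\Omega)^d$, and it lies in $\cH$ by mollification. Statement (1) follows by density.
\end{proof}

\begin{proposition}\label{PropReduction}
If $|T|\leq2$ and $v\in L^2(\Omega)^d$, then
\begin{equation}\label{EstReduction}
\Big|\int_\Omega Tv\cdot\nabla\Theta\Big|\leq\frac1\delta\Big|\int_\Omega T(\cM_\phi v)_d\Big|+C\delta^{1/2}\|v_h\|_{\Omega_\delta}.
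\end{equation}
\end{proposition}

\begin{proof}
By \eqref{DefTheta} and \eqref{DefM}, we have $(\cM_\phi v)_d=\chi'(z/\delta)\,(gv_d-\nabla g\cdot\Psi[v])$. Hence
\[
v\cdot\nabla\Theta=\frac1\delta(\cM_\phi v)_d+\nabla g\cdot\Big(\chi(z/\delta)v_h+\frac1\delta\chi'(z/\delta)\Psi[v]\Big).
\]
The last term is supported in $\Omega_\delta$. By \eqref{EstPsi} its $L^2$ norm is at most $C\|v_h\|_{\Omega_\delta}$. Since $\|T\|_{\Omega_\delta}\leq C\delta^{1/2}$, we obtain \eqref{EstReduction}.
\end{proof}

\subsection{A coercive form and a compact self-adjoint operator}

On $\cV(D_j)$ consider the bilinear form
\[
\cB_j(\xi,\zeta)=\int_{D_j}\nabla\xi:\nabla\zeta .
\]
It is continuous, and it is coercive by \eqref{EstPoincare}. For $F\in L^2(D_j)$, the Riesz theorem provides a unique $\xi^F\in\cV(D_j)$ such that
\[
\cB_j(\xi^F,\zeta)=\int_{D_j}F\zeta_d\qquad\text{for all }\zeta\in\cV(D_j).
\]
We define $S_jF=\xi^F_d$. This is the vertical velocity that the buoyancy $F$ would produce if the cell were closed by rigid walls. In a horizontally periodic layer, the corresponding operator acts on the wave number $k$ as $k^2(\partial_z^2-k^2)^{-2}$. Up to the factor $k^2$ and the boundary conditions, it is thus the inverse of the viscous part of the fourth-order operator of \cite{Ngu22}.

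\begin{proposition}\label{PropOperator}
The operator $S_j$ is compact, self-adjoint and non-negative on $L^2(D_j)$. The seminorm $[F]_j=(\int_{D_j}F\,S_jF)^{1/2}$ satisfies
\begin{equation}\label{EqDual}
[F]_j=\sup\Big\{\int_{D_j}F\zeta_d:\ \zeta\in\cV(D_j),\ \|\nabla\zeta\|\leq1\Big\}\leq\delta\|F\|_{D_j}.
\end{equation}
Moreover, with $[F]^2=\sum_j[F]_j^2$, for $|T|\leq2$ and $v\in\cV(\Omega)$ we have
\begin{equation}\label{EstFlux}
\Big|\int_\Omega Tv\cdot\nabla\Theta\Big|\leq C\Big(\frac{[T]}\delta+\delta^{3/2}\Big)\|\nabla v\|.
\end{equation}
\end{proposition}

\begin{proof}
The identity $\int F'S_jF=\cB_j(\xi^{F'},\xi^F)$ shows that $S_j$ is self-adjoint and non-negative, and that $[F]_j=\|\nabla\xi^F\|$. This is the supremum in \eqref{EqDual}, and it is at most $\delta\|F\|_{D_j}$ by \eqref{EstPoincare}. Compactness follows from Rellich's theorem.

Since $\cM_\phi v=\sum_j\cM_{\theta_j\phi}v$, Lemma \ref{LemCutoff}(2) and \eqref{EqDual} yield
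\[
\Big|\int_\Omega T(\cM_\phi v)_d\Big|\leq C\sum_j[T]_j\|\nabla v\|_{D_j}\leq C[T]\,\|\nabla v\|.
\]
We insert this and $\|v_h\|_{\Omega_\delta}\leq\delta\|\nabla v\|$ into \eqref{EstReduction} to get \eqref{EstFlux}.
\end{proof}

For $|T|\leq2$, the inequality in \eqref{EqDual} gives
\begin{equation}\label{EstTrivial}
[T]_j\leq C\delta^{1+d/2},\qquad[T]\leq C\delta^{3/2}.
\end{equation}
This alone leads to the exponent $1/3$. We shall see that the dynamics forces $[T]$ to be much smaller.

\subsection{A field that detects the imposed temperature}

Since $g$ is not constant on $\Sigma_0$, there is $h\in C_c^\infty(\Sigma_0)$ with $\int h=0$ and $\int gh=1$. Since $\Sigma$ is connected, $h=\dv_hG$ for some $G\in C_c^\infty(\Sigma)^{d-1}$. Fix $\beta\in C_c^\infty((0,1))$ with $\int\beta=1$, and define
\[
Z=\Big(-\frac1\delta G(y)\beta'(z/\delta),\ h(y)\beta(z/\delta)\Big),\qquad m_\delta(T)=\frac1\delta\int_\Omega TZ_d.
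\]
The field $Z$ is solenoidal and belongs to $C_c^\infty(\Omega_\delta)^d$, and
\begin{equation}\label{EstZ}
|\nabla^kZ|\leq C\delta^{-1-k}\qquad(0\leq k\leq3).
\end{equation}
The number $m_\delta(T)$ measures how much of the imposed temperature contrast survives at heights of order $\delta$.

\begin{lemma}\label{LemContrast}
If $T-g\in X$, then
\begin{equation}\label{EstContrast}
|m_\delta(T)-1|\leq C\delta^{1/2}\|\nabla T\|.
\end{equation}
If $v\in\cV(\Omega)$, then
\begin{equation}\label{EstZv}
\Big|\int_\Omega\nabla v:\nabla Z\Big|\leq C\delta^{-3}|\Psi[v]|_\delta,\qquad\Big|\int_\Omega v\otimes v:\nabla Z\Big|\leq C\|\nabla v\|^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $m_\delta(g)=1$. The function $Z_d$ is supported in $\Sigma_0\times(0,\delta)$ and $\|Z_d\|\leq C\delta^{1/2}$. On that set, \eqref{EstPoincare} bounds the $L^2$ norm of $T-g$ by $\delta\|\partial_zT\|$. This proves \eqref{EstContrast}.

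By \eqref{EqStream}, every $W\in C_c^\infty(\Omega_\delta)^d$ satisfies
\begin{equation}\label{EqParts}
\int_\Omega v\cdot W=\int_\Omega\Psi[v]\cdot(\nabla_hW_d-\partial_zW_h).
\end{equation}
We take $W=-\Delta Z$. Since $\|\nabla^3Z\|\leq C\delta^{-7/2}$ by \eqref{EstZ}, the first bound in \eqref{EstZv} follows. The second integral in \eqref{EstZv} is at most $C\delta^{-2}\|v\|_{\Omega_\delta}^2\leq C\|\nabla v\|^2$.
\end{proof}

\section{A priori energy estimates}\label{SectApriori}

Let $(u,T)$ be a weak solution of \eqref{EqB}, and let $N=\langle\|\nabla T\|^2\rangle=\limsup_{t\to\infty}\Nus(t)$. By Lemma \ref{LemMax} there is $t_0$ such that
\begin{equation}\label{BoundT}
|T|\leq2\qquad\text{for }t\geq t_0.
\end{equation}
The interval $[0,t_0]$ contributes $o(1)$ to all the time averages below.

\subsection{Global balances}

\begin{proposition}\label{PropBalances}
We have
\begin{equation}\label{EstPY}
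\overline{\|\nabla u\|^2}\leq\Ra\int_\Sigma\big(\overline T(y,H)-\overline T(y,0)\big)\,dy+o(1)\leq4|\Sigma|\,\Ra+o(1),
\end{equation}
\begin{equation}\label{EstN}
N\leq C\Big(\frac1\delta+\delta^{3/2}\Ra^{1/2}+\frac{\Ra^{1/2}}\delta\big\langle[T]^2\big\rangle^{1/2}\Big),
\end{equation}
and
\begin{equation}\label{EstM}
|m_\delta(\overline T)|\leq\frac{C}{\Ra\,\delta^4}|\Psi[\overline u]|_\delta+\frac C{\Pra\,\delta}+o(1).
\end{equation}
\end{proposition}

\begin{proof}
The function $z$ belongs to $X$, so \eqref{WeakT} gives
\[
\frac d{dt}\int_\Omega zT=\int_\Omega Tu_d-\int_\Omega\partial_zT.
\]
Since $T$ is bounded, the time average of the left-hand side is $o(1)$. Together with \eqref{EnergyIne} and \eqref{BoundT}, this proves \eqref{EstPY}, which is the estimate of \cite{PY02}. If $\Pra<\infty$, it also shows that $\|u(t)\|^2=O(t)$ as $t\to\infty$.

Next we test \eqref{WeakT} with $T-\Theta\in X$. Since $\int Tu\cdot\nabla T=0$, we find
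\[
\frac12\frac d{dt}\|T-\Theta\|^2+\|\nabla T\|^2=\int_\Omega\nabla T\cdot\nabla\Theta-\int_\Omega Tu\cdot\nabla\Theta.
\]
By Young's inequality and averaging in time,
\begin{equation}\label{EstBackground}
N\leq\|\nabla\Theta\|^2+2\Big\langle\Big|\int_\Omega Tu\cdot\nabla\Theta\Big|\Big\rangle.
\end{equation}
Now \eqref{EstN} follows from \eqref{EstFlux}, the Cauchy--Schwarz inequality in time and \eqref{EstPY}.

Finally we take $\zeta=Z$ in \eqref{WeakU} and average over $[0,t]$:
\[
\Ra\,\delta\,m_\delta(\overline T)=\int_\Omega\nabla\overline u:\nabla Z-\frac1\Pra\int_\Omega\overline{u\otimes u}:\nabla Z+\frac1{\Pra\,t}\int_\Omega(u(t)-u(0))\cdot Z.
\]
The last term is $o(1)$. We bound the other two by \eqref{EstZv} and \eqref{EstPY}, and obtain \eqref{EstM}.
\end{proof}

\subsection{Estimates of the buoyancy in a cell}

The main estimate of the paper is the following.

\begin{proposition}\label{PropKey}
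For $0<\Pra\leq\infty$,
\begin{equation}\label{EstKey}
\big\langle[T]^2\big\rangle^{1/2}\leq C\Big(\frac1\Ra+\frac{\delta^3}\Pra\Big)\big\langle\|\nabla u\|^2\big\rangle^{1/2}+\frac{C\delta^2}\Pra N^{1/2}.
\end{equation}
\end{proposition}

\noindent\textbf{Strategy of the proof.} For $\Pra=\infty$ the estimate can be read off from the Stokes equation. For finite $\Pra$ there are two obstacles. The first is $\partial_tu$, which the energy does not control. We remove it by averaging over the viscous time of one cell, during which the temperature changes little. The second is the Reynolds stress, which is quadratic in $u$ and may concentrate in a few cells. In those cells we use \eqref{EstTrivial} instead of the momentum equation.

Assume for now that $\Pra<\infty$. Let $I\subset[t_0,\infty)$ be an open interval of length $\tau=\delta^2/\Pra$. Choose $\eta\in C_c^\infty(I)$ with
\[
0\leq\eta\leq C/\tau,\qquad|\eta'|\leq C/\tau^2,\qquad\int_I\eta=1,
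\]
and set
\[
T_I=\int_I\eta(s)T(s)\,ds,\qquad a_j^2=\frac1\tau\int_I\|\nabla u\|_{D_j}^2,\qquad b_j^2=\frac1\tau\int_I\|\nabla T\|_{D_j}^2.
\]

\begin{lemma}\label{LemAverage}
For every $j$,
\[
[T_I]_j\leq C\Big(\frac1\Ra+\frac{\delta^3}\Pra\Big)a_j.
\]
\end{lemma}

\begin{proof}
Let $\zeta\in\cV(D_j)$ with $\|\nabla\zeta\|\leq1$. Its extension by zero belongs to $\cV(\Omega)$, so \eqref{WeakU} gives
\[
\Ra\int_{D_j}T_I\zeta_d=\int_I\!\int_{D_j}\Big(\eta\,\nabla u:\nabla\zeta-\frac{\eta'}\Pra\,u\cdot\zeta-\frac\eta\Pra\,u\otimes u:\nabla\zeta\Big).
\]
The first term on the right is at most $Ca_j$. By \eqref{EstPoincare}, applied to $u$ and to $\zeta$, the second is at most $C\delta^2a_j/(\Pra\,\tau)=Ca_j$. By \eqref{EstL4}, the third is at most $C\delta^{2-d/2}a_j^2/\Pra$. In view of \eqref{EqDual},
\[
[T_I]_j\leq\frac{Ca_j}\Ra+\frac{C\delta^{2-d/2}a_j^2}{\Pra\,\Ra}.
\]
On the other hand $|T_I|\leq2$, so $[T_I]_j\leq C\delta^{1+d/2}$ by \eqref{EstTrivial}. For non-negative numbers we have $\min(A+B,B')\leq A+\sqrt{BB'}$. Therefore
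\[
[T_I]_j\leq\frac{Ca_j}\Ra+C\Big(\frac{\delta^3}{\Pra\,\Ra}\Big)^{1/2}a_j,
\]
and the lemma follows from Young's inequality.
\end{proof}

\begin{lemma}\label{LemOscillation}
For every $j$ and every $t\in I$,
\[
[T(t)-T_I]_j\leq\frac{\delta^2}\Pra\,(2\delta a_j+b_j).
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be as in the previous proof. Then $\zeta_d\in H_0^1(D_j)\subset X$. For $s,t\in I$, it follows from \eqref{WeakT}, \eqref{BoundT} and \eqref{EstPoincare} that
\[
\Big|\int_{D_j}(T(t)-T(s))\zeta_d\Big|\leq\int_I\big(2\|u\|_{D_j}+\|\nabla T\|_{D_j}\big)\leq\tau(2\delta a_j+b_j).
\]
We integrate against $\eta(s)\,ds$ and take the supremum over $\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropKey}]
If $\Pra=\infty$, then \eqref{WeakU} and \eqref{EqDual} give $\Ra\,[T]_j\leq\|\nabla u\|_{D_j}$ at almost every time. We square, sum over $j$ and average in time.

If $\Pra<\infty$, we add the estimates of Lemmas \ref{LemAverage} and \ref{LemOscillation}, square, integrate over $I$ and sum over $j$. The cells have bounded overlap, so
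\[
\int_I[T]^2\leq C\Big(\frac1\Ra+\frac{\delta^3}\Pra\Big)^2\int_I\|\nabla u\|^2+\frac{C\delta^4}{\Pra^2}\int_I\|\nabla T\|^2.
\]
Sum this over the intervals $I=(t_0+n\tau,t_0+(n+1)\tau)$, $n\geq0$, that meet $(t_0,t)$. They are disjoint and lie in $(0,t+\tau)$. Dividing by $t$ and letting $t\to\infty$, we obtain \eqref{EstKey}.
\end{proof}

\section{Nonlinear heat transport}\label{SectNonlinear}

\subsection{Proof of Theorem \ref{ThmUpper}}

Note that $\Ra\geq1$ and that every $\delta\leq\delta_R$ is admissible. By \eqref{EstN} and \eqref{EstTrivial},
\[
N\leq C\big(\delta^{-1}+\delta^{1/2}\Ra^{1/2}\big).
\]
The choice $\delta=\Ra^{-1/3}$ gives the known bound $N\leq C\,\Ra^{1/3}$. This proves the theorem for $\Pra\leq1$, and it shows that $N$ is always finite.

Let $1\leq\Pra\leq\infty$. Inserting \eqref{EstKey} and \eqref{EstPY} into \eqref{EstN}, we get
\[
N\leq C\Big(\frac1\delta+\delta^{3/2}\Ra^{1/2}+\frac{\delta^2\Ra}\Pra+\frac{\delta\,\Ra^{1/2}}\Pra N^{1/2}\Big).
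\]
By Young's inequality the last term contributes at most $N/2+C\delta^2\Ra/\Pra^2$. Since $N<\infty$ and $\Pra\geq1$, it follows that
\[
N\leq\frac C\delta\Big(1+(\Ra\,\delta^5)^{1/2}+\frac{\Ra\,\delta^3}\Pra\Big).
\]
We choose $\delta=\min\big(\Ra^{-1/5},(\Pra/\Ra)^{1/3}\big)$. The bracket is then at most $3$, and \eqref{UpperBound} follows.\qed

\subsection{Proof of Theorem \ref{ThmRossby}}

Let $\delta\leq\min(1,H)$. By \eqref{EstPsi}, \eqref{EstPoincare}, Jensen's inequality and \eqref{EstPY}, we have for large $t$
\begin{equation}\label{Chain}
|\Psi[\overline u]|_\delta\leq\delta\,|\overline u_h|_\delta\leq\delta^{3/2}\Big(\overline{\|\nabla u\|^2}\Big)^{1/2}\leq C\delta^{3/2}\Ra^{1/2}.
\end{equation}
By \eqref{EstContrast} and Jensen's inequality,
\begin{equation}\label{EstMNu}
|m_\delta(\overline T)-1|\leq C\big(\delta\,\Nus(t)\big)^{1/2}.
\end{equation}

\noindent\textbf{Part 1.} Let $\Pra\geq\Ra^{1/5}$ and $\delta=K_1\delta_R$, where $1\leq K_1\leq K$. From \eqref{EstM} and \eqref{Chain},
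\[
|m_\delta(\overline T)|\leq CK_1^{-5/2}+CK_1^{-1}+o(1).
\]
We fix $K_1$ so large that the right-hand side is at most $1/2$ for large $t$. Then \eqref{EstMNu} gives $\delta\,\Nus(t)\geq c$, which is statement (1).

\medskip\noindent\textbf{Part 2.} Let $\Pra\geq\Ra^{2/5}$. Part 1 and Theorem \ref{ThmUpper} show that $\Nus(t)\asymp\Ra^{1/5}$ for large $t$. Now take $\delta=\sigma\delta_R$. By \eqref{EstMNu} we can fix $\sigma\in(0,1)$, depending only on $\Sigma$, $\Sigma_0$ and $g$, such that $m_\delta(\overline T)\geq3/4$ for large $t$. The second term in \eqref{EstM} is at most $C\delta_R/\sigma\leq C/(\sigma K)$. We fix $K\geq K_1$ so that this is at most $1/8$. Then \eqref{EstM} yields $|\Psi[\overline u]|_\delta\geq c\,\Ra\,\delta^4$ for large $t$, and so
\[
|\Psi[\overline u]|_{\delta_R}\geq\sigma^{1/2}|\Psi[\overline u]|_\delta\geq c\,\Ra^{1/5}.
\]
Thus, for $\delta=\delta_R$, both ends of \eqref{Chain} are comparable to $\Ra^{1/5}$, and hence so are the two middle terms. This proves \eqref{Law1} and the first relation in \eqref{Law2}. The second relation in \eqref{Law2} follows from the first and from \eqref{EstPY}.\qed

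\subsection{Proof of Theorem \ref{ThmFG}}

Put $\|v\|_\varepsilon^2=\|v_h\|^2+\varepsilon\|v_d\|^2$. Then
\[
\int_\Omega\mathsf Av\cdot v=\|v\|_\varepsilon^2,\qquad\Big|\int_\Omega\mathsf Av\cdot\zeta\Big|\leq C\|v\|_\varepsilon\|\zeta\|_\varepsilon.
\]
Lemma \ref{LemMax} again gives \eqref{BoundT}. By \eqref{WeakFG}, $\|u\|_\varepsilon^2=\int Tu_d$. Testing the temperature equation with $z$ and with $T-\Theta$, as in the proofs of \eqref{EstPY} and \eqref{EstBackground}, we obtain
\begin{equation}\label{EstFG}
\big\langle\|u\|_\varepsilon^2\big\rangle\leq4|\Sigma|\kappa,\qquad\kappa N\leq\frac{C\kappa}\delta+2\Big\langle\Big|\int_\Omega Tu\cdot\nabla\Theta\Big|\Big\rangle.
\end{equation}

Since $\varepsilon\leq1$, Lemma \ref{LemCutoff}(1) gives $\|\cM_\phi u\|_\varepsilon\leq C\|u\|_\varepsilon$. It also allows the choice $\zeta=\cM_\phi u$ in \eqref{WeakFG}, so that
\[
\Big|\int_\Omega T(\cM_\phi u)_d\Big|\leq C\|u\|_\varepsilon^2.
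\]
By \eqref{EstReduction} and \eqref{EstFG}, we get $\kappa N\leq C(\kappa/\delta+(\kappa\delta)^{1/2})$. The choice $\delta=\kappa^{1/3}$ gives
\begin{equation}\label{UpperFG}
N\leq C\kappa^{-1/3}.
\end{equation}

For the lower bounds we take $\zeta=Z$ in \eqref{WeakFG}. This gives $\delta\,m_\delta(\overline T)=\int\overline u\cdot W$, where $W=(Z_h-fZ_h^\perp,\varepsilon Z_d)$. Identity \eqref{EqParts} holds for this $W$, because $W_h$ is differentiated only in $z$, and it extends to $v\in\cH$ by density. By \eqref{EstZ}, \eqref{EstPsi} and \eqref{EstFG}, we have for large $t$
\begin{equation}\label{ChainFG}
|m_\delta(\overline T)|\leq C\delta^{-2}|\Psi[\overline u]|_\delta,\qquad|\Psi[\overline u]|_\delta\leq\delta^{1/2}\|\overline u_h\|\leq C(\kappa\delta)^{1/2}.
\end{equation}
For $\delta=K\kappa^{1/3}$ with $K$ large, this gives $|m_\delta(\overline T)|\leq1/2$. Estimate \eqref{EstMNu} does not use the equations, and it yields $\Nus(t)\geq c\,\kappa^{-1/3}$.

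Finally take $\delta=\sigma\kappa^{1/3}$ with $\sigma\in(0,1)$ a small constant. By \eqref{EstMNu} and \eqref{UpperFG}, we have $m_\delta(\overline T)\geq1/2$ for large $t$. The first inequality in \eqref{ChainFG} then gives
\[
|\Psi[\overline u]|_{\kappa^{1/3}}\geq\sigma^{1/2}|\Psi[\overline u]|_\delta\geq c\,\kappa^{2/3}.
\]
The matching upper bound is the second inequality in \eqref{ChainFG} with $\delta=\kappa^{1/3}$.\qed

\appendix

\section{Some standard estimates}\label{AppUseful}

\noindent\textbf{Poincar\'e inequalities in a layer.} Let $Q=q\times(0,\delta)$, with $q\subset\R^{d-1}$ open. If $F,\partial_zF\in L^2(Q)$ and $F=0$ at $z=0$, then integration in $z$ gives
\begin{equation}\label{EstPoincare}
\|F\|_Q\leq\delta\|\partial_zF\|_Q.
\end{equation}
We apply this to $\Psi[v]$, to $\nabla_h\Psi[v]$ and to $\partial_z\Psi[v]=v_h$. For $v\in L^2(\Omega)^d$ and $v\in H_0^1(\Omega)^d$ respectively, we obtain
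\begin{equation}\label{EstPsi}
\|\Psi[v]\|_Q\leq\delta\|v_h\|_Q,\qquad\|\nabla\Psi[v]\|_Q\leq\delta\|\nabla v\|_Q.
\end{equation}

\noindent\textbf{Sobolev inequality in a cell.} The space $H^1$ embeds in $L^4$ on the box $(-1,1)^{d-1}\times(0,1)$. By scaling and \eqref{EstPoincare}, every $v\in H_0^1(\Omega)^d$, extended by zero, satisfies
\begin{equation}\label{EstL4}
\|v\|_{L^4(Q_j)}^2\leq C\delta^{-d/2}\big(\|v\|_{Q_j}^2+\delta^2\|\nabla v\|_{Q_j}^2\big)\leq C\delta^{2-d/2}\|\nabla v\|_{D_j}^2.
\end{equation}
The constant does not depend on the way the side wall cuts $Q_j$.

\medskip\noindent\textbf{Maximum principle.}

\begin{lemma}\label{LemMax}
For every weak solution of \eqref{EqB} or \eqref{EqFG} there is $t_0$ such that $|T|\leq2$ for $t\geq t_0$. If $0\leq T(0)\leq1$, one can take $t_0=0$.
\end{lemma}

\begin{proof}
Put $\kappa=1$ in the case of \eqref{EqB}. Let $\vartheta=(T-1)_+$ or $\vartheta=(-T)_+$. Since $0\leq g\leq1$, the function $\vartheta$ is bounded and belongs to $L^2_{loc}([0,\infty);X)$. For $p\geq2$ we test the temperature equation with $\pm p\,\vartheta^{p-1}$. The transport term is the integral of $u$ against a gradient, so it vanishes. Hence
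\[
\frac d{dt}\int_\Omega\vartheta^p=-\frac{4(p-1)\kappa}p\,\|\nabla\vartheta^{p/2}\|^2.
\]
These identities do not involve $u$, and they are the same as for the heat equation. For $p=2$, the Poincar\'e inequality on $X$ shows that $\|\vartheta(t)\|$ decays exponentially, and that it vanishes if $\vartheta(0)=0$. Together with the Sobolev inequality on $X$, the identities give $\|\vartheta(t+1)\|_{L^\infty}\leq C'\|\vartheta(t)\|$ by Moser's iteration \cite{Mos64}. Here $C'$ depends on $\Omega$, $\Gamma_0$ and $\kappa$, which affects only $t_0$. Thus $\|\vartheta(t)\|_{L^\infty}\to0$.
\end{proof}

\end{document}
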